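# Multi-Item Auctions with Correlated Bidders are Logarithmically Hard

Claude

*Autonomous unpublished manuscript*

**Abstract**

We study revenue-maximizing truthful auctions for several items, when the valuations of the $n$ bidders are correlated and their distribution is accessed through an oracle. For a single item, polynomially many queries yield a constant fraction of the optimal revenue. Dobzinski, Fu and Kleinberg [STOC'11] asked what can be done for several items.

We show that the best approximation ratio attainable with polynomially many queries is $(1+o(1))\ln n$. The upper bound holds for all monotone valuations. The lower bound holds already for single-minded bidders with known bundles. It applies to every truthful-in-expectation mechanism that makes $n^{o(\log\log n)}$ queries, whatever its running time.

We also show that no constant ratio is attainable for unit-demand bidders, although their optimal auction is computable in polynomial time when the distribution is listed explicitly. Additive bidders behave differently: they admit a polynomial-time 4-approximation under arbitrary correlation.

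# 1 Introduction

Myerson [13] found the optimal auction for one item and bidders with independent values. For correlated values, Ronen [15] showed that a simple auction comes within a factor of 2. His *lookahead auction* conditions on all bids but the highest, and makes the best offer to the remaining bidder. It reads only a tiny part of the distribution. This matters, because a joint distribution on $n$ values is typically of exponential size.

Ronen and Saberi [16] captured this feature in the *oracle model*, where the mechanism must query the probabilities that it needs. Dobzinski, Fu and Kleinberg [7] proved that in the *explicit model*, where the entire support is listed, a linear program finds the optimal truthful-in-expectation auction. Applying the program to the few highest bidders, they improved the ratio in the oracle model to $3/2+\epsilon$. Chen et al. [5] sharpened the analysis to $1+1/e+\epsilon$, and Dobzinski and Uziely [8] showed that this is tight for these auctions.

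The linear program of [7] also handles additive bidders, unit-demand bidders and general single-parameter domains, but only in the explicit model. Multi-item auctions in the oracle model were left open. We divide this problem into three questions.

**Question I: Lookahead for Several Items**

Can the lookahead idea be carried over to multi-dimensional valuations? Yao's Best-Guess reduction [18] does so for additive bidders, with a loss of a factor of 9, provided that different items are independent. For gross substitutes valuations even one bidder poses an intractable problem [6]. The natural test cases are therefore additive and unit-demand bidders with arbitrary correlation, for which the one-bidder problem is easy.

**Question II: Reducing Revenue to Welfare**

In single-parameter domains, revenue maximization reduces to welfare maximization if the values are independent [13] or explicitly listed [7]. In the oracle model, Chawla, Fu and Karlin [4] obtain a 2-approximation for matroids. Is a constant ratio possible whenever welfare can be maximized?

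**Question III: Lower Bounds for All Mechanisms**

The lower bounds of [16, 8] concern particular families, such as ascending auctions and lookahead auctions. The NP-hardness result of Papadimitriou and Pierrakos [14] concerns deterministic mechanisms. How much revenue must be lost by an arbitrary randomized mechanism that is limited only in how much of the distribution it reads?

**Our Results**

Our main result determines the price of oracle access, including the leading constant: *the best approximation ratio of a truthful-in-expectation combinatorial auction that makes polynomially many queries is $(1+o(1))\ln n$.* The mechanism appears in Section 3 and the lower bound in Section 6. The hard instances have single-minded bidders with known bundles, and maximizing welfare in them is trivial. The answer to Question II is therefore negative.

Question I has different answers for the two test cases. In Section 3 we show that *additive bidders admit a polynomial-time 4-approximation with no independence assumption.* In Section 5 we show that *for unit-demand bidders, every mechanism that makes $n^c$ queries has approximation ratio $(\log n)^{\Omega(1/c)}$.* The latter bound passes to every larger class, including OXS and gross substitutes valuations.

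Both lower bounds are unconditional, and so address Question III. They have a common source. A mechanism that serves a bidder must also satisfy the other types that this bidder might have had. Commitments made at many different profiles can collide at a single profile, where only a few of them can be honored. Section 4 isolates this difficulty as a problem of selecting axis-parallel lines in a grid. We construct weighted grids in which a good selection exists, but finding it requires peeling off $r$ nested layers of hidden structure. Each layer multiplies the number of queries by a polynomial factor.

**Open Questions**

We do not determine the exact ratio for unit-demand bidders. With $n^c$ queries it lies between $(\log n)^{\Omega(1/c)}$ and $O(\log n)$. Is $(\log n)^\epsilon$ attainable in polynomial time for every $\epsilon>0$? We also do not know whether the $\ln n$ lower bound holds for subadditive valuations, or what the best constant is for additive ones. Our results have no bearing on the single-item questions raised in [7].

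**Relation to Earlier Techniques**

The lower bounds are the main contribution, and the upper bounds are short combinations of known ideas. The additive mechanism is a version of Yao's. We analyze it by halving prices, as in the approximate marginal mechanism lemma [17, 11]. The general mechanism combines lookahead with VCG under a random fee per winner. Micali and Valiant [12] used such fees to earn a logarithmic fraction of the welfare of all bidders but the highest. We coordinate the fees by consensus rounding [9].

The line selection problem is a packing linear program that has to be solved locally. Kuhn, Moscibroda and Wattenhofer [10] bound the number of distributed rounds needed for such programs. Query lower bounds for matching appear in [3], and for non-adaptive algorithms in [2]. We need a superpolynomial bound for adaptive algorithms, with a large gap, on an instance that fits the geometry of bid profiles. We prove it from scratch. The two-sided step at the end of our coupling is in the spirit of Aaronson's relational adversary method [1]. Encoding information in a modular sum of values, as we do in Section 6, also occurs in [8].

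# 2 Preliminaries

**Mechanisms**

There are $n$ bidders and $m$ items. A valuation $v_i$ is a monotone function on bundles with $v_i(\emptyset)=0$. It is *additive* if a bundle is worth the sum of the values of its items, and *unit-demand* if a bundle is worth their maximum. A *single-minded bidder with a known bundle* has one private number, which is her value for any superset of a publicly known bundle.

A mechanism maps bids to a random allocation and nonnegative payments. It is *truthful in expectation* if, for all bids of the others, each bidder maximizes her expected utility by reporting her valuation. We also require this expected utility to be nonnegative. As in [7], payments can then be collected in proportion to realized values, which makes the mechanism individually rational ex post.

The profile $v$ is drawn from a distribution $\mathcal D$ with finite support. We write OPT for the optimal expected revenue of a truthful-in-expectation mechanism. An *$\alpha$-approximation* earns at least $\mathrm{OPT}/\alpha$ for every $\mathcal D$.

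A *menu* is a set of lotteries with prices, and always includes the empty lottery at price 0. We use one result from the literature. For a single additive or unit-demand bidder with an explicitly listed distribution, an optimal menu is computable in polynomial time [7, Theorems A.3 and A.4].

**The Oracle Model**

The mechanism is given the support $V_i$ of each marginal of $\mathcal D$. A query specifies valuations for any subset of the bidders and returns their exact joint probability. Conditional probabilities are thus available as well. Queries may depend on the bids, on random coins and on earlier answers, and we count the queries made in one run. "Polynomial" refers to $n$, $m$ and $\sum_i|V_i|$. In our hard instances these quantities are all at most $n^3$.

# 3 Lookahead Mechanisms for Several Items

In this section we prove the two upper bounds. Both mechanisms query only the conditional distribution of each $v_i$ given $v_{-i}$, which takes $\sum_i|V_i|$ queries. If a menu is to be computed from a conditioning event of probability zero, it consists of the empty lottery alone.

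**Theorem 3.1** *For additive bidders there is a truthful-in-expectation 4-approximation that runs in polynomial time in the oracle model.*

**Theorem 3.2** *For arbitrary valuations there is a truthful-in-expectation mechanism that makes $\sum_i|V_i|$ queries and has approximation ratio $\ln n+\ln\ln n+O(1)$.*

The second mechanism needs only optimal one-bidder menus and welfare maximization with a fee per winner. It therefore runs in polynomial time for unit-demand bidders, and for the instances of Section 6.

## 3.1 Additive Valuations

**Proof:** (of Theorem 3.1) Let $\beta_{ij}=\max_{i'\ne i}v_{i'j}$ and $s_{ij}=\max(v_{ij}-\beta_{ij},0)$. We run each of the following auctions with probability $1/2$.

1. **Second Price:** Sell every item in a separate second-price auction. Denote the expected revenue by $R_1$.
2. **Surplus Lookahead:** For each $i$, compute an optimal menu for an additive bidder whose values are distributed as $s_i$ conditioned on $v_{-i}$. Bidder $i$ pays the price of the lottery $q$ that $s_i$ chooses. She receives each item $j$ with $v_{ij}>\beta_{ij}$ with probability $q_j$, and pays a further $\beta_{ij}$ when she does. Denote the expected revenue by $R_2$.

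The second auction is feasible because an item goes only to its unique highest bidder. It is truthful because a lottery $q$ is worth at most $q\cdot s_i$ to bidder $i$ after the per-item payments, with equality when she is truthful.

Fix an optimal mechanism, a bidder $i$ and $v_{-i}$, and halve all prices in the menu that $i$ faces. Suppose that $v_i$ chooses $(q,p)$ in the original menu and $s_i$ chooses $(q',p'/2)$ in the new one. Then
$$q\cdot v_i-p\ge q'\cdot v_i-p',\qquad q'\cdot s_i-p'/2\ge q\cdot s_i-p/2 .$$
Adding the inequalities and using $v_i\ge s_i$ gives $p'/2\ge p/2-q\cdot(v_i-s_i)$.

Now $v_{ij}-s_{ij}=\min(v_{ij},\beta_{ij})$ is at most the second-highest value for item $j$, and the optimal mechanism allocates $j$ with total probability at most 1. Summing over bidders and taking expectations gives $R_2\ge \mathrm{OPT}/2-R_1$. □

## 3.2 General Valuations

Let $T_i$ be bidder $i$'s value for the set of all items. Let $W$ be the optimal welfare, and let $W_{-i}$ be the optimal welfare without $i$. Call $i$ *dominant* if $T_i>W_{-i}$. Since $W_{-i}\ge T_j$ for $j\neq i$, at most one bidder is dominant.

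Let $\mathrm{VCG}_\tau$ be the VCG mechanism for the valuations obtained by subtracting $\tau$ from every nonempty bundle, where each winner pays $\tau$ on top of her VCG payment. It is truthful, and every winner pays at least $\tau$. Assume $n\ge3$, set $\Gamma=n\ln n$, and consider three auctions.

1. **Dominant Lookahead:** For each $i$, compute an optimal menu for $v_i$ conditioned on $v_{-i}$ and on $i$ being dominant. Offer her only the entries priced above $W_{-i}$.
2. **Buyout:** If a bidder $i$ is dominant, sell her all items at price $W_{-i}$.
3. **Random Fee:** Draw $\xi\in[0,1)$ uniformly. Let $\tau_i$ be the largest number of the form $\Gamma^{\xi+j}$, $j\in\mathbb Z$, that is at most $W_{-i}$. Give bidder $i$ her bundle and payment in $\mathrm{VCG}_{\tau_i}$, or nothing if $W_{-i}=0$.

All three are truthful, since the offer to $i$ depends only on $v_{-i}$ and $\xi$. The first two serve only a dominant bidder, so they are feasible.

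**Lemma 3.3** *The Random Fee auction is feasible. On a profile with no dominant bidder its expected revenue is at least $W/\lambda$, where $\lambda=\ln\Gamma/(1-n/\Gamma)$.*

**Proof:** If $\tau_i<\tau_j$, then $\tau_j>W_{-i}\ge T_j$, and so $j$ wins nothing. Hence all winners take their bundles from the same run of VCG.

Suppose that no bidder is dominant and $W>0$, and let $T=\max_iT_i$. Then $T\le W_{-i}\le W$ for all $i$. Therefore any number $\Gamma^{\xi+j}$ in $(W/\Gamma,T]$ equals $\tau_i$ for every $i$. These numbers have density $1/(\tau\ln\Gamma)$ at $\tau$.

Let $W(\tau)$ be the optimal welfare net of fees, and let $n(\tau)$ be the number of winners in $\mathrm{VCG}_\tau$. The function $W(\tau)$ is piecewise linear with slope $-n(\tau)$. It satisfies $W(T)=0$ and $W(\tau)\ge W-n\tau$. The expected revenue is thus at least
$$\int_{W/\Gamma}^{T}\frac{\tau\, n(\tau)}{\tau\ln\Gamma}\,d\tau=\frac{W(W/\Gamma)}{\ln\Gamma}\ge\frac W\lambda .\qquad\square$$

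**Proof:** (of Theorem 3.2) Let $R_1,R_2,R_3$ be the expected revenues of the three auctions. Deleting the cheap entries in the first auction costs at most $W_{-i}$ on a profile where $i$ is dominant, because a type whose entry survives keeps it. Hence an optimal mechanism collects at most $R_1+R_2$ from dominant bidders.

On the same profiles it collects at most $W_{-i}$ from the other bidders, for a total of at most $R_2$. On all other profiles it collects at most $W$. So $\mathrm{OPT}\le R_1+2R_2+\lambda R_3$. Running the auctions with probabilities proportional to $1,2,\lambda$ gives ratio $3+\lambda=\ln n+\ln\ln n+O(1)$. □

# 4 The Line Selection Problem

In this section we prove the query lower bound that underlies both hardness results.

Consider the grid $[K]^k$. A *line* in direction $\rho\in[k]$ is a set of $K$ points that agree outside coordinate $\rho$. Let $\mathcal L$ be the set of lines and $\Lambda=|\mathcal L|=kK^{k-1}$. A set of lines is *$b$-sparse* if every point lies on at most $b$ of them.

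A *weighting* is a function $\omega:\mathcal L\to\mathbb Z_{\ge0}$ such that, for every $\rho$ and $a$, some line of positive weight has its $\rho$-th coordinate fixed to $a$. A *sum query* specifies a direction and values for some of the other coordinates. It returns the total weight of the lines in that direction that agree with these values.

**Definition 4.1** *A* selection rule *of capacity $\kappa$ is a randomized algorithm that receives a point $w$, makes sum queries, and selects at most $\kappa$ of the $k$ lines through $w$. Let $y(\ell,w)$ be the probability that it selects $\ell$ at $w$. Its* value *on $\omega$ is*
$$\mathrm{val}=\sum_{\ell}\frac{\omega(\ell)}{\omega(\mathcal L)}\,x(\ell),\qquad\text{where } x(\ell)=\min_{w\in\ell}y(\ell,w).$$

**Theorem 4.2** *Let $K$ be sufficiently large and $b=\lceil\ln^2K\rceil$. Let $r$ be an integer with $20\le r\le\ln\ln K$, and let $1/\ln^2K\le p\le 1/(10r)$. There is a dimension $k=K^{o(1)}$ with the following property. For every selection rule of capacity $\kappa\ge1$ that makes at most $K^{r/10}$ queries, there are a weighting $\omega$ and a $b$-sparse set $A$ such that*
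$$\frac{\omega(A)}{\omega(\mathcal L)}\ge\frac{p^{r-1}}3\qquad\text{and}\qquad \mathrm{val}\le 6r\,p^r\cdot\frac{\kappa}{b}.$$

A rule of capacity $b$ that knew $A$ could select all of its lines. The theorem says that a rule with few queries gets only an $O(rp)$ fraction of that value.

## 4.1 The Random Weighting

Set
$$\epsilon=\frac p{5b},\qquad B=bp^{-r},\qquad S=\left\lceil\frac{(4B)^r}\epsilon\right\rceil,\qquad k=\left\lceil\frac{2S^2B}\epsilon\right\rceil,\qquad\theta=\frac b{2k}.$$
The numbers $1/\epsilon$, $B$, $S$ and $k$ are at most $\exp(O((\ln\ln K)^3))=K^{o(1)}$, uniformly in $r$ and $p$. Define $q$ by $(1-q)^K=1-p$, so that $p\le Kq\le2p$. We draw $\omega$ in three stages.

1. **Needles.** Each pair $(w,d)\in[K]^k\times[r]$ is a *needle of level $d$* independently with probability $q$. Let $N_d(\ell)$ indicate that $\ell$ contains a needle of level $d$. For a fixed line these indicators are independent, each with mean $p$.

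2. **Presence.** Let $C_d=2\theta p^{1-d}$. For every line put $\theta_0(\ell)=\theta$ and
$$\theta_d(\ell)=\theta_{d-1}(\ell)+\frac{N_d(\ell)}p\bigl(C_d-\theta_{d-1}(\ell)\bigr),\qquad d=1,\dots,r.$$
Each line is independently *present* with probability $\theta_r(\ell)$. Let $\pi(\ell)$ indicate presence.

3. **Noise.** Partition $[K]$ into intervals with lengths between $\sqrt K$ and $2\sqrt K$. Let $\sigma(a)$ be the first element of the interval containing $a$. A line is *noisy* if one of its fixed coordinates $a$ satisfies $\sigma(a)=a$. Let $\eta(\ell)$ be independent and uniform on $\{1,\dots,U\}$ for noisy lines, where $U=\lceil K^{1/4}\rceil$. Let $\eta(\ell)=0$ for the other lines.

Set $\omega=\pi+\eta$. Because of the noise, $\omega$ is always a weighting. The total noise is at most $\Lambda kU/\sqrt K=o(\Lambda\theta p/b)$.

Induction gives $\theta\le\theta_d(\ell)\le C_{d+1}$. Hence every presence probability is at most $C_{r+1}=B/k\le1/2$. The recursion is designed so that each level conceals all the levels below it.

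**Claim 4.3** *Let $d<r$ and fix $N_j(\ell)$ for all $j\ne d+1$. The expectation of $\theta_r(\ell)$ over $N_{d+1}(\ell)$ does not depend on $N_1(\ell),\dots,N_d(\ell)$.*

**Proof:** The expectation of $\theta_{d+1}(\ell)$ is $C_{d+1}$. Moreover, $\theta_r(\ell)$ is an affine function of $\theta_{d+1}(\ell)$ whose coefficients depend only on $N_{d+2}(\ell),\dots,N_r(\ell)$. □

Call a line *good* if it is present and contains no needle, and denote this event by $E_\ell$. For $u\in\ell$, let $E_{\ell,u}$ be the event that $\ell$ is present and $(u,1)$ is its only needle. The following lemma is the heart of the proof.

**Lemma 4.4** *Fix $\ell$ and $u\in\ell$. For every algorithm that makes at most $K^{r/10}$ sum queries, the probabilities of acceptance conditioned on $E_\ell$ and on $E_{\ell,u}$ differ by at most $p/b$.*

We prove the lemma in Appendix A.

## 4.2 Proof of Theorem 4.2

We use two claims. Let $A$ be the set of good lines none of whose points lies on more than $b$ good lines. This set is $b$-sparse.

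**Claim 4.5** *With probability $1-o(1)$ we have $|A|\ge0.8\Lambda\theta$ and $1.9\Lambda\theta p^{1-r}\le\omega(\mathcal L)\le2.1\Lambda\theta p^{1-r}$.*

**Proof:** A line is good with probability $(1-p)^r\theta\ge0.9\theta$. Condition on this event and fix a point of the line. The other lines through the point are good independently, each with probability at most $\theta=b/(2k)$. By the Chernoff bound, at least $b$ of them are good with probability at most $e^{-b/6}=o(1/K)$. Hence $\mathbb E|A|\ge(0.9-o(1))\Lambda\theta$.

The expected number of present lines is $\Lambda C_r=2\Lambda\theta p^{1-r}$.

Both counts are sums of $\Lambda$ indicators. The indicator of $\ell$ is determined by the needles and presence coins on the lines that meet $\ell$, so it is independent of all but $(kK)^3$ of the others. Both variances are therefore at most $\Lambda(kK)^3=o((\Lambda\theta)^2)$. Chebyshev's inequality and the bound on the total noise finish the proof. □

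**Claim 4.6** $\mathbb E\sum_\ell\omega(\ell)x(\ell)\le5r\Lambda\theta p\kappa/b$.

**Proof:** At every point $w$ we have $\sum_{\ell\ni w}x(\ell)\le\sum_{\ell\ni w}y(\ell,w)\le\kappa$. So the sum of $x(\ell)$ over lines that contain a needle is at most $\kappa$ times the number of needles. Its expectation is at most $\kappa rqK^k$.

Next consider good lines. A line whose only needle has level 1 is present with probability $\theta(1+1/p)$. Therefore
$$\Pr[E_{\ell,u}]=\Pr[E_\ell]\cdot\frac q{1-q}\Bigl(1+\frac1p\Bigr)\ge\frac{\Pr[E_\ell]}K .$$
Apply Lemma 4.4 to the algorithm that runs the rule at $u$ and accepts if $\ell$ is selected. This gives
$$\mathbb E[x(\ell)\mathbf 1_{E_\ell}]\le\sum_{u\in\ell}\frac{\Pr[E_\ell]}K\,\mathbb E[y(\ell,u)\mid E_\ell]\le\sum_{u\in\ell}\mathbb E[y(\ell,u)\mathbf 1_{E_{\ell,u}}]+\frac{\theta p}b .$$
Summed over $\ell$, the first term is at most $\kappa$ times the expected number of needles of level 1, that is, $\kappa qK^k$.

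Since $qK^k\le2p\Lambda/k=4\Lambda\theta p/b$, we obtain $\mathbb E\sum_\ell\pi(\ell)x(\ell)\le(4r+5)\Lambda\theta p\kappa/b$. The noise adds $o(\Lambda\theta p/b)$. □

By Markov's inequality, $\sum_\ell\omega(\ell)x(\ell)\le10r\Lambda\theta p\kappa/b$ with probability at least $1/2$. Some outcome satisfies both this bound and Claim 4.5, and that outcome proves Theorem 4.2. □

# 5 Unit-Demand Bidders

In this section we rule out a constant approximation for unit-demand bidders.

**Theorem 5.1** *Let $n$ be sufficiently large, let $L=\lfloor\ln n/(2\ln\ln n)\rfloor$, and let $r\ge20$ be an integer with $(10r)^r\le L$. Every truthful-in-expectation mechanism for $n$ unit-demand bidders that makes at most $n^{r/11}$ queries has approximation ratio at least $L^{1/r}/(40r)$. This holds on instances with $m,|V_i|\le n^{1+o(1)}$, and even against the best deterministic mechanism.*

Taking $r$ constant, and then $r=\lfloor\ln L/(2\ln\ln L)\rfloor$, we obtain:

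**Corollary 5.2** *For every constant $c\geq 1$, a mechanism for unit-demand bidders that makes $n^c$ queries has ratio $(\log n)^{\Omega(1/c)}$. A constant ratio requires $n^{\Omega(\log\log n/\log\log\log n)}$ queries.*

## 5.1 The Distribution

We use Theorem 4.2 with $K=n$ and $p=L^{-1/r}$. Let $n_0=n-k+1$. Since $L^L\le\sqrt n$, we have $kL^L\le n_0$.

The items form $n_0$ *blocks*. Block $s$ consists of the items $(s,1),\dots,(s,L)$ and $b$ *spare* items. There are two kinds of valuations.

- **Buyer** $(s,t)$, for $s\in[n_0]$ and $t\in[L]$. She has value $L^t$ for item $(s,t)$ and for every item outside block $s$. She has value 0 for the other items of block $s$.
- **Guard** $(\rho,a,t)$, with *role* $\rho\in[k]$, *label* $a\in[K]$ and $t\in\{2,\dots,L\}$. She has the same value $h_{\rho,a,t}\in(L^t/2,L^t]$ for every item. The numbers $h_{\rho,a,t}$ are distinct.

Given a weighting $\omega$, define $\mathcal D_\omega$ as follows, with all draws independent.

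1. Draw a line $\ell$ with probability proportional to $\omega(\ell)$.
2. For each fixed coordinate $\rho$ of $\ell$, with value $a_\rho$, create a guard $(\rho,a_\rho,t)$ with $t$ uniform.
3. For each block $s$, create a buyer $(s,t)$ with $\Pr[t]=\gamma L^{-t}$, where $\gamma\ge1$ is the normalizing constant.
4. Assign these $n$ valuations to the bidders in uniformly random order.

The marginal supports do not depend on $\omega$. The probability of a partial profile is a known factor times the probability that $\ell$ has the fixed coordinates named by the specified guards. Hence a query to $\mathcal D_\omega$ can be answered with $2k$ sum queries.

The idea is as follows. A buyer can be charged her full value only through the items of her own block. Such an offer also attracts the guard that she might have been. Satisfying that guard with an item from another block would give higher buyer types a cheap alternative. So the guard must be served from the same block, which has room for few guards.

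## 5.2 Analysis

**Lemma 5.3** *If $A$ is $b$-sparse, some deterministic truthful mechanism earns $n_0\gamma L\cdot\omega(A)/\omega(\mathcal L)$ on $\mathcal D_\omega$.*

**Proof:** Say that bidder $i$ is *invited to block $s$* if $v_{-i}$ consists of one buyer for each block other than $s$, and $k-1$ guards with distinct roles whose labels define a line of $A$. An invited bidder may take any one spare item of block $s$ for free, or any one item $(s,t)$ at price $L^t$. Other bidders get nothing.

The menu of $i$ depends only on $v_{-i}$. It remains to show that all invited bidders can receive a favorite option simultaneously. Suppose that $i$ is invited to block $s$.

- If $v_i$ is a buyer of block $s$, then exactly the buyers are invited, each to her own block. Each buyer $(s',t)$ takes item $(s',t)$, which is optimal for her.
- If $v_i$ is a guard with the missing role, the labels of the $k$ guards form a point. The invited bidders are the guards that correspond to lines of $A$ through this point. There are at most $b$ of them.
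- If $v_i$ repeats the role of a guard or the block of a buyer, only these two bidders can be invited.
- If $v_i$ is any other valuation, only $i$ is invited.

In the second and third cases all invitations are to block $s$, and each invited bidder values all items of that block equally. We give these bidders distinct spare items.

Finally, whenever $\ell\in A$, each buyer pays $\sum_t\gamma L^{-t}L^t=\gamma L$ in expectation. □

Now fix a truthful-in-expectation mechanism. We define a selection rule from it.

1. Given $w$, choose a block $s$ uniformly. Create buyers for the other blocks as in $\mathcal D_\omega$.
2. For every $\rho\in[k]$, create a guard $(\rho,w_\rho,t)$ with $t$ uniform.
3. Order the $n$ valuations at random and run the mechanism, answering its queries according to $\mathcal D_\omega$.
4. Select the line through $w$ in direction $\rho$ if the guard with role $\rho$ receives an item of block $s$.

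The capacity of this rule is $L+b\le2b$.

**Lemma 5.4** *The revenue of the mechanism on $\mathcal D_\omega$ is at most $n_0\gamma(4+L\cdot\mathrm{val})$.*

**Proof:** Condition on $\ell$, and let $\rho$ be its direction. Let $i$ be the buyer of block $s$, fix $v_{-i}$, and fix any $w\in\ell$.

When $i$ reports buyer $(s,t)$, let $z_t$ be the probability that she receives a bundle of positive value to that buyer, and let $P_t$ be her expected payment. When she reports guard $(\rho,w_\rho,t)$, let $g_t$ be the probability that she receives an item of block $s$. Let $o_t$ be the probability that she receives an item outside it, and let $P'_t$ be her expected payment.

Let $t\ge2$ and $h=h_{\rho,w_\rho,t}$. The guard does not gain by reporting buyer $(s,t-1)$, who pays at most $L^{t-1}$. Hence $h(g_t+o_t)-P'_t\ge hz_{t-1}-L^{t-1}$, and so
$$o_t-P_t'/h\ge z_{t-1}-g_t-2/L .$$
Buyer $(s,t)$ does not gain by reporting the guard, so $L^tz_t-P_t\ge L^to_t-P_t'$. Using $h\le L^t$ and $P'_t\ge0$, we get
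$$P_t/L^t\le z_t-(o_t-P'_t/h)\le z_t-z_{t-1}+g_t+2/L .$$
Also $P_1/L\le z_1$. The sum telescopes, and the expected payment of $i$ is
$$\gamma\sum_{t=1}^LP_t/L^t\le\gamma\Bigl(3+\sum_{t=2}^Lg_t\Bigr).$$

Now let $s$ be uniform. The triple $(s,i,v_{-i})$ has the same law as in the selection rule at $w$, where $i$ is the bidder holding role $\rho$. Therefore $\mathbb E\sum_tg_t=(L-1)y(\ell,w)$. Since $w\in\ell$ was arbitrary, the buyers together pay at most $n_0\gamma(3+Lx(\ell))$ in expectation. The guards pay at most $kL^L\le n_0\gamma$. Averaging over $\ell$ proves the lemma. □

**Proof:** (of Theorem 5.1) The rule makes at most $2kn^{r/11}\le n^{r/10}$ sum queries. Take $\omega$ and $A$ from Theorem 4.2, and recall that $Lp^r=1$. By Lemma 5.4 the mechanism earns at most $n_0\gamma(4+12r)\le13rn_0\gamma$. By Lemma 5.3 a deterministic mechanism earns at least $n_0\gamma Lp^{r-1}/3=n_0\gamma L^{1/r}/3$. □

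# 6 A Tight Bound for Single-Minded Bidders

In this section we show that the ratio in Theorem 3.2 is asymptotically optimal.

**Theorem 6.1** *Every truthful-in-expectation mechanism for $n$ single-minded bidders with known bundles that makes at most $n^{(\ln\ln n)/12}$ queries has approximation ratio at least $(1-o(1))\ln n$. This holds on instances with $m\le n^2$ and $|V_i|\le2n$, in which welfare can be maximized in linear time.*

**Corollary 6.2** *For single-minded bidders with known bundles, and for every class of valuations containing them, the best approximation ratio attainable with polynomially many queries is $(1+o(1))\ln n$.*

## 6.1 The Distribution

We use Theorem 4.2 with $K=n$, $r=\lfloor\ln\ln n\rfloor$ and $p=1/\ln^2n$. Let $M=\lceil6bp^{1-r}\rceil$ and $G=Mk=n^{o(1)}$.

Form $G$ *groups* of $n_0=\lfloor n/G\rfloor$ bidders, indexed by $(c,\rho)\in[M]\times[k]$. Leftover bidders always have value 0, and we ignore them. The $k$ groups with first index $c$ make up *table* $c$.

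Create one item for each pair of bidders in different groups. The bundle of a bidder consists of the items of the pairs that contain her. A set of bidders can therefore win together exactly when it lies within one group.

Let $\delta=1/\ln n$ and $u_t=(1+\delta)^t$ for $0\le t<L$. Here $L$ is the largest integer for which $H=u_{L-1}$ is at most $n_0/(G\ln n)$. Let $f_t=\gamma/u_t$, with $\gamma$ chosen so that $f$ is a distribution. Then $\gamma\ge\delta/(1+\delta)$ and $(1+\delta)^L\ge n^{1-o(1)}$, so
$$\gamma L\ge(1-o(1))\ln n .$$
Choose a residue modulo $L$ that the sum of $n_0$ independent samples from $f$ attains with probability $Z\le1/L$. Note that $Z>0$. We call the condition that the indices sum to this residue the *checksum*.

A bidder with value $u_t$ is a *buyer*. A bidder with value $H+a/K$, for $a\in[K]$, is a *guard* with label $a$. In $\mathcal D_\omega$ the tables are independent, and table $c$ is drawn as follows.

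1. Draw a line $\ell_c$ with probability proportional to its weight. Let $\rho$ be its direction.
2. Group $(c,\rho)$ is *open*. All its members are buyers. Their indices are independent samples from $f$, conditioned on the checksum.
3. Every other group $(c,\rho')$ is *closed*. A uniformly chosen member is a guard, labeled by coordinate $\rho'$ of $\ell_c$. The other members are buyers with independent indices from $f$.

Again the marginal supports do not depend on $\omega$. The probability of a partial profile is a product over tables. Each factor is a known linear combination of at most $k$ sum queries, one per direction, divided by $\omega(\mathcal L)$. So a query to $\mathcal D_\omega$ costs at most $2kM$ sum queries.

The checksum determines the index $t_i$ of a member of an open group from the indices $t_{-i}$ of the other members. Since $f_tu_t=\gamma$ for all $t$, every function $F$ satisfies
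$$\mathbb E\bigl[u_{t_i}F(t_{-i})\bigr]=\frac\gamma Z\,\mathbb E_{\rm ind}\bigl[F(t_{-i})\bigr],\tag{1}$$
where on the right the indices are independent samples from $f$. In particular, the expected total value of an open group is
$$Y=n_0\gamma/Z\ge(1-o(1))\,n_0\ln n.\tag{2}$$

## 6.2 Analysis

**Lemma 6.3** *If $A$ is $b$-sparse and $\omega(A)/\omega(\mathcal L)\ge p^{r-1}/3$, then $\mathrm{OPT}\ge(1-o(1))Y$.*

**Proof:** Call a profile *legal* if the procedure above can produce it for some choice of lines. Bidder $i$ is *invited* if, for some value $u$, the profile $(u,v_{-i})$ is legal and $i$ belongs to the open group of a table whose line is in $A$. The checksum makes $u$ unique. Let $\nu$ be the number of tables in that profile whose line is in $A$.

With probability $1/\max(\nu,b)$, we offer an invited bidder her bundle at price $u$. The offer depends only on $v_{-i}$, so it is truthful. For feasibility it suffices that the largest offer probabilities of the groups sum to at most 1. In that case we can choose one group at random and make offers only within it.

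If $v$ is legal, the invited bidders fill $\nu$ groups, and the condition holds. Otherwise, let $i$ be invited. Only her table is illegal, so all invited bidders belong to it.

- If $v_i$ is a buyer value, all invited bidders belong to her group.
- If $v_i$ is a guard value, the $k$ guards of the table form a point. The invited bidders are the at most $b$ guards that correspond to lines of $A$ through it.
- For any other value, only $i$ is invited.

The condition holds in each case.

Conditioned on the lines, the expected revenue is $Y\min(1,\nu/b)$. The variable $\nu$ is binomial with mean at least $2b$, so $\nu\ge b$ with probability $1-o(1)$. □

Fix a truthful-in-expectation mechanism, and define a selection rule.

1. Given $w$, choose a table $c$ uniformly.
2. Draw every group $(c,\rho)$ as a closed group whose guard has label $w_\rho$.
3. Draw the other tables as in $\mathcal D_\omega$. Each of their lines can be sampled coordinate by coordinate with at most $2kK$ sum queries.
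4. Run the mechanism. Select the line through $w$ in direction $\rho$ if the guard of group $(c,\rho)$ wins.

This rule has capacity 1.

**Lemma 6.4** *The revenue of the mechanism on $\mathcal D_\omega$ is at most $(1+o(1))n_0+MY\cdot\mathrm{val}$.*

**Proof:** We bound the payments of three kinds of bidders.

*Guards.* At most one guard wins, so the guards pay at most $2H=o(n_0)$ in expectation.

*Buyers in closed groups.* Given the other values, the index of such a buyer is distributed as $f$. Let $z_t$ and $P_t$ be her winning probability and expected payment at value $u_t$, with $z_{-1}=P_{-1}=0$. Truthfulness and individual rationality give $P_t-P_{t-1}\le u_t(z_t-z_{t-1})$. Let $R_t=u_t\sum_{j\ge t}f_j$ and $R_L=0$. Her expected payment is at most
$$\sum_tR_t(z_t-z_{t-1})=\sum_tf_t\varphi_tz_t,\qquad\text{where }\varphi_t=\frac{R_t-R_{t+1}}{f_t}=\frac{u_t^2}H .$$
The virtual values $\varphi_t$ lie in $[0,H]$ and have mean $R_0=1$.

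All winners belong to one group. So these buyers together pay at most the expected maximum, over closed groups, of the sum of virtual values in the group. Condition on the lines and the positions of the guards. Each sum then has mean at most $n_0$ and variance at most $n_0H$. The expected maximum is at most $n_0+\sqrt{Gn_0H}=(1+o(1))n_0$.

*Buyers in open groups.* Condition on $\ell_c=\ell$, with direction $\rho$, and fix any $w\in\ell$. A member $i$ of group $(c,\rho)$ pays at most $u_{t_i}$ times her winning probability. By monotonicity, this probability can only grow if she reports the guard value with label $w_\rho$.

Apply (1) with $F$ equal to the latter probability, and sum over $i$. The group pays at most $Y$ times the probability that the rule selects $\ell$ at $w$, given that it chose table $c$. The average of this bound over $c$ is $Yy(\ell,w)$. Choose $w$ to minimize it, and recall that all the $\ell_c$ have the same law. The open groups therefore pay at most $MY\cdot\mathrm{val}$ in total. □

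**Proof:** (of Theorem 6.1) The rule makes at most $2kKM+2kMn^{(\ln\ln n)/12}\le n^{r/10}$ sum queries. Take $\omega$ and $A$ from Theorem 4.2. Then
$$M\cdot\mathrm{val}\le7bp^{1-r}\cdot6rp^r/b=42rp=o(1/\ln n).$$
By Lemma 6.4 and (2), the mechanism earns at most $(1+o(1))Y/\ln n$. By Lemma 6.3, $\mathrm{OPT}\ge(1-o(1))Y$. □

**Remark:** Both lower bounds use truthfulness at profiles of probability zero, as the definition in [7] permits. They also hold for distributions with full support on $V_1\times\dots\times V_n$. Mixing in the uniform distribution with weight $n^{-3}$ changes every revenue by at most $1/n$, and the oracle is simulated in the same way.

# A Appendix for Section 4

We prove Lemma 4.4. Denote the line in the lemma by $\ell_0$. A *world* is an outcome of the needles, the presence bits and the noise. We couple a first world, conditioned on $E_{\ell_0}$, with a second world, conditioned on $E_{\ell_0,u}$.

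The worlds start out differing in one needle of level 1. We hide each difference of level $d$ by introducing a few differences of level $d+1$. Visible differences then occur only at level $r$, in places that are hard to guess.

## A.1 The Coupling

We *expose* lines one at a time. Exposing a line determines, in both worlds, its presence bit and the needles at all its points. A needle is *found* if it lies on an exposed line in at least one world. It is *mismatched* if it exists in exactly one world. Initially only $\ell_0$ is exposed. It is present in both worlds, and $(u,1)$ is mismatched.

As long as some unexposed line $\ell$ contains a mismatched needle $(w,d)$ with $d<r$, we expose the first such line in a fixed order. By Claim A.1 below, $(w,d)$ is the only found needle on $\ell$. Call the points of $\ell$ that lie on no exposed line *new*. A step has three parts.

1. For every level other than $d+1$, draw the needles at the new points, identically in both worlds.
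2. In each world, $N_{d+1}(\ell)$ and $\pi(\ell)$ now have a known joint conditional law. Draw the two presence bits from a maximal coupling. Then draw the two values of $N_{d+1}(\ell)$ from a maximal coupling of their laws given the respective presence bits.
3. Independently, draw a subset of the new points that contains each with probability $q$, conditioned on being nonempty. Place needles of level $d+1$ on this subset in each world where $N_{d+1}(\ell)=1$.

If $N_{d+1}(\ell)=1$ in exactly one world, we say that $\ell$ *branches* in that world. The needles drawn in the step are the *children* of $(w,d)$. The found needles thus form a tree rooted at $(u,1)$. Each edge has a direction, namely that of the line on which the child was drawn.

We stop and declare *failure* after a step in which one of the following happens.

- (F1) The two presence bits differ.
- (F2) The number of mismatched needles exceeds $S$.
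- (F3) The line branches and has the same direction as an earlier branching line.
- (F4) The number of found needles exceeds $K^{1/4}$.
- (F5) A needle drawn in this step has the same $\rho$-th coordinate as another found needle, where $\rho$ is the direction of the line.

When the process stops, with or without failure, we complete both worlds. We use the same needles at all unexposed points, and the same uniform presence coin for each unexposed line. Every step draws the variables of each world from their correct conditional law, so both worlds have the required distributions. The noise is added in Section A.2.

**Claim A.1** *As long as there is no failure, an unexposed line contains at most one found needle.*

**Proof:** A needle inherits its $\rho$-th coordinate from its nearest ancestor, possibly itself, that was drawn on a line in direction $\rho$. If there is no such ancestor, it inherits the coordinate from the root. Since (F5) has not occurred, distinct sources supply distinct values. Hence two needles differ in every coordinate that occurs as a direction on the tree path between them.

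If two found needles lie on a common line, all edges of this path must therefore have the direction of that line. That line is then the one on which these edges were drawn, and it is exposed. □

**Claim A.2** *The probability of failure is at most $3\epsilon$.*

**Proof:** There are at most $kS$ steps. Distinct lines share at most one point, so in each step all but at most $kS+1$ points are new.

Let $p'$ be the probability that the new points contain a needle of level $d+1$. Then $0\le p-p'\le(kS+1)q$. After part 1, the worlds agree on $N_j(\ell)$ for all $j>d+1$. By Claim 4.3, their presence probabilities would be equal if $p'$ were equal to $p$. So they differ by at most $2(p-p')$. Over all steps, (F1) has probability at most $K^{-1+o(1)}$.

Next we bound the probability that, in a given step, the presence bits agree and the line branches. Both bits are 1 with probability at most $B/k$. If both are 0, then in each world the conditional probability of $N_{d+1}(\ell)=1$ lies in
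$$\bigl[\,p'(1-B/k),\ p'/(1-B/k)\,\bigr].$$
This interval has length at most $B/k$. The probability in question is thus at most $2B/k$.

The subset in part 3 has expected size at most $1+Kq\le2$. So, in steps without (F1), a mismatched needle has at most $4B$ mismatched children in expectation. The expected number of mismatched needles is therefore at most $\sum_{j<r}(4B)^j\le(4B)^r$. Hence (F2) occurs without (F1) with probability at most $\epsilon$.

Before failure there are at most $S$ branching lines. Through each mismatched needle, at most $S$ lines have the direction of an earlier branching line. So (F3) occurs without (F1) with probability at most $S^2\cdot2B/k\le\epsilon$.

Each step draws at most $2rKq\le1$ needles in expectation, so (F4) has probability at most $(kS+1)K^{-1/4}$.

Finally, consider (F5) in a given step. Repeating the coordinate of an earlier needle has probability at most $2rqK^{1/4}$. Two needles drawn at the same point have different levels, so they exist together in one of the worlds. This has probability at most $2K(rq)^2$.

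The contributions of (F1), (F4) and (F5) sum to at most $K^{-1/4+o(1)}\le\epsilon$. □

## A.2 Hiding the Difference from Sum Queries

Suppose that there is no failure. Let $\pi$ and $\pi'$ be the presence bits of the two worlds, and call $\ell$ *changed* if $\pi(\ell)\ne\pi'(\ell)$. A changed line is unexposed and contains exactly one mismatched needle, which has level $r$. There are at most $kS$ changed lines.

The path from the root to this needle has $r-1$ edges. They lie on branching lines with distinct directions. Let $J(\ell)$ be the set of these directions, excluding the direction of $\ell$. Then $|J(\ell)|\ge r-2$.

For $I\subseteq J(\ell)$, let $\ell^I$ be the line obtained from $\ell$ by applying $\sigma$ to the coordinates in $I$. Define a function on lines by
$$\chi_\ell=\sum_{I\subseteq J(\ell)}(-1)^{|I|}\mathbf 1_{\ell^I}.$$
The function
$$\Delta=\sum_{\ell\text{ changed}}\bigl(\pi'(\ell)-\pi(\ell)\bigr)(\chi_\ell-\mathbf 1_\ell)$$
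is supported on noisy lines, and $\|\Delta\|_1\le2^rkS$. In case of failure put $\Delta=0$.

Draw the noise $\eta$ of the first world independently of everything so far. On noisy lines let $\eta'=\eta+\Delta$, reduced modulo $U$ into $\{1,\dots,U\}$. Each of $\eta$ and $\eta'$ has the correct law and is independent of the process of Section A.1.

Except with probability $2^rkS/U\le\epsilon$, no reduction modulo $U$ takes place. Call the coupling *successful* if this is so and there was no failure. In that case the two weightings satisfy
$$\omega'-\omega=\sum_{\ell\text{ changed}}\bigl(\pi'(\ell)-\pi(\ell)\bigr)\chi_\ell.\tag{3}$$

Say that a sum query *matches* a branching line in direction $j$ if it specifies a value for coordinate $j$, and some mismatched needle drawn on that line has its $j$-th coordinate in the same interval as this value. Let $h=\lceil(r-2)/2\rceil$.

**Claim A.3** *In a successful coupling, a query with different answers in the two worlds matches at least $h$ lines that branch in the same world.*

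**Proof:** By (3), the query has a nonzero sum on some $\chi_\ell$. It must specify every $j\in J(\ell)$, since otherwise the terms for $I$ and $I\cup\{j\}$ cancel. The specified value must be $a_j$ or $\sigma(a_j)$, where $a_j$ is the $j$-th coordinate of $\ell$.

The directions on the path are distinct, so $a_j$ is the $j$-th coordinate of a mismatched needle drawn on the branching line in direction $j$. Hence the query matches at least $r-2$ branching lines. At least half of them branch in the same world. □

**Claim A.4** *Condition on one entire world, and fix a query. The probability that there is no failure and the query matches $h$ lines that branch in the other world is at most $K^{-r/9}$.*

**Proof:** At every moment, conditioned on the history of the process, the unexposed part of either world has its original conditional law. We may therefore generate the conditioned world and the history in another order. First draw the conditioned world in full. Then run the process, reading that world's variables as they are exposed, and drawing the variables of the other world from their conditional law in each step.

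In this order, when a line branches in the other world, the subset in part 3 is drawn with fresh randomness. It has expected size at most 2, and there are at least $K/2$ new points. By symmetry it contains each new point with probability at most $4/K$. So the query matches the line with probability at most $8/\sqrt K$, whatever happened before.

Without failure there are at most $S$ branching lines. The probability of $h$ matches is therefore at most
$$\binom Sh\Bigl(\frac8{\sqrt K}\Bigr)^h\le K^{-h/4}\le K^{-r/9},$$
where the last inequality uses $r\ge20$. □

**Proof:** (of Lemma 4.4) Run the algorithm on both worlds with the same coins. Suppose that the coupling is successful and the outputs differ. The first query that receives different answers is made in both runs. By Claim A.3 it matches $h$ lines that branch in one of the worlds. In particular, it is a query of the run on the opposite world.

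The queries of a run are determined by its world and the coins. By Claim A.4 and a union bound over both runs, the event above has probability at most $2K^{r/10}K^{-r/9}\le\epsilon$. The coupling is unsuccessful with probability at most $4\epsilon$. Hence the outputs differ with probability at most $5\epsilon=p/b$. □
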